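\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Navigating $\mathrm{SL}_2(\mathbb{Z}/q\mathbb{Z})$ without randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11Y16; Secondary: 05C25, 11A55, 20H05}
\keywords{Cayley graphs, navigation, derandomization, continued fractions, Hecke operators}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that writes any element of $\SL_2(\Z/q\Z)$ as a product of $O(\log q\log\log q)$ copies of the two standard unipotent generators, in time polynomial in $\log q$. No inverses appear in the product. Larsen obtained this length in 2003 for prime $q$, using both random choices and inverses. Our algorithm also computes short preimages for Z\'emor's hash function.

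The proof rests on a deterministic construction of fractions with prescribed residues modulo $q$ and small partial quotients. The digits of the fraction are chosen greedily, guided by a Margulis function for a Hecke operator.
\end{abstract}
\maketitle

\section{Introduction}

Let $q\ge3$ be an integer, and let
\[
R=\mat1101,\qquad L=\mat1011 .
\]
The reductions of these matrices generate $\SL_2(\Z/q\Z)$. By a \emph{word} we mean a string in $R^{\pm1}$ and $L^{\pm1}$, written out letter by letter. It is \emph{positive} if it contains only $R$ and $L$.

The group has at least $q^3/2$ elements, so most of them are represented only by words of length $\gg\log q$. Selberg's spectral gap theorem implies that length $O(\log q)$ always suffices. This argument offers no efficient way to find the words, and for prime $q$, Lubotzky \cite[Proposition 8.1.1, Problem 8.1.2]{lubotzky} asked for an algorithm that finds them in time polynomial in $\log q$. This is known as the \emph{navigation problem}.

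It is natural to lift the given element to $\SL_2(\Z)$ and run the Euclidean algorithm. The length of the resulting word is essentially a sum of partial quotients, and for the obvious lifts it is a power of $q$. The difficulty is already present for $R^{(q+1)/2}$. Larsen overcame it by a random search.

\begin{theorem}[\cite{larsen}]\label{thm:larsen}
There is a randomized polynomial time algorithm that, given a prime $p$ and $X\in\SL_2(\Z/p\Z)$, finds a word of length $O(\log p\log\log p)$ that represents $X$.
\end{theorem}

As far as we know, no deterministic polynomial time algorithm has been found for this problem, whatever the length of the words it outputs. We provide one, with no loss in the length.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an integer $q\ge3$ and $X\in\SL_2(\Z/q\Z)$, finds a positive word of length $O(\log q\log\log q)$ that represents $X$. It uses $O((\log q)^6)$ bit operations.
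\end{theorem}

The theorem is unconditional, and the algorithm does not need the factorization of $q$. It goes beyond Theorem~\ref{thm:larsen} in three ways: there is no randomness, the modulus is arbitrary, and the words are positive. It does not remove the factor $\log\log q$. Thus Lubotzky's problem in its strongest form, with length $O(\log q)$, remains open, for randomized algorithms as well.

Positive words matter in cryptography. Z\'emor \cite{zemor} proposed to hash a bit string by reading it as a positive word and evaluating it in $\SL_2(\Z/p\Z)$. Tillich and Z\'emor \cite{tz} found collisions by a probabilistic lifting method. McKemmie and Srivastava \cite{ms} recently gave a preimage attack with words of length $O((\log p)^2)$. Their algorithm is randomized and needs to factor large integers, and the bound on the length assumes that the lifts it produces behave like random matrices. Theorem~\ref{thm:main} gives shorter preimages with none of these requirements.

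Navigation is much easier when the generators contain a distorted unipotent element. Babai, Kantor and Lubotzky \cite{bkl} obtained length $O(\log p)$ by including a diagonal matrix among the generators, which allows one to use Horner's rule. For $\SL_n$ with $n\ge3$, the distortion is already present over $\Z$, and Kassabov and Riley \cite{kr} gave a fast algorithm. Nothing of this kind is available in the virtually free group $\SL_2(\Z)$.

Our problem is also related to the existence of fractions with a given denominator and small partial quotients. Almost all fractions with denominator $c$ have a sum of partial quotients of order $\log c\log\log c$, see \cite{ruk,abh}. Recent work of Shkredov \cite{shkredov} and Zhang \cite{zhang} on Zaremba's conjecture produces much better fractions. These are existence results, and we do not use them. The issue here is to find even one typical fraction without sampling.

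\subsection{Proof outlines}\label{sec:outline}

For a rational number $x\in(0,1)$ with continued fraction $x=[0;b_1,\ldots,b_r]$, where $b_r\ge2$, we put
\[
S(x)=b_1+\ldots+b_r .
\]
Let $u\in(\Z/q\Z)^\times$. We say that a reduced fraction $a/c\in(0,1)$ \emph{lies over $u$} if
\[
a\equiv u\bmod q\qquad\text{and}\qquad c\equiv0\bmod q .
\]
Such a fraction gives a word of length $S(a/c)$ that is upper triangular modulo $q$, and conjugating $R$ by it gives $R^{u^2}$. Building general elements from triangular ones in this way is the strategy of Larsen \cite{larsen}. We need the following version, which works for all moduli and avoids inverses.

\begin{prop}\label{prop:reduction}
Let $q\ge3$ and $\ell\ge1$ be integers. Suppose that we have a subroutine which, given $u\in(\Z/q\Z)^\times$, returns a fraction $x$ over $u$ with $S(x)\le\ell$. Then for any $X\in\SL_2(\Z/q\Z)$, we can deterministically find a positive word of length at most $128\ell+108$ that represents $X$. This takes at most $17$ calls to the subroutine and $O(\ell^3)$ further bit operations.
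\end{prop}

The subroutine is supplied by the next result, which is the main new ingredient.

\begin{theorem}\label{thm:fractions}
There is a deterministic algorithm that, given $q\ge3$ and $u\in(\Z/q\Z)^\times$, finds a fraction $x$ over $u$ with
\[
S(x)=O(\log q\log\log q).
\]
It uses $O((\log q)^6)$ bit operations, and the denominator of $x$ is $q$ times a power of $2$.
\end{theorem}

Theorem~\ref{thm:main} is immediate from these two statements.

We explain the idea behind Theorem~\ref{thm:fractions}. It is easy to choose a numerator so that the continued fraction begins well, but this gives no control over how it ends. Instead, we start with an arbitrary fraction $x$ over $u$ with even denominator, and we repeatedly put a new digit \emph{in front} of it:
\[
x\longmapsto \frac{x+j}{M},\qquad j\in\{0,\ldots,M-1\}.
\]
Here $M$ is a power of $2$ of size about $(\log q)^3$. The new fraction again lies over $u$. These $M$ maps come from the Hecke operator of degree $M$, and they alter all the partial quotients at once, the last ones included. A very large partial quotient shrinks for most $j$, and grows only for a few.

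We measure this using a weighted sum of the partial quotients. The weight is linear up to a threshold of about $(\log q)^2$ and grows like a square root beyond it. On average over $j$, this sum contracts by a power of $M$, up to an additive term of size $\log q\log\log q$. We can evaluate the sum by the Euclidean algorithm, so we can choose the best $j$. After $O(\log q/\log M)$ steps only the additive term is left, and the denominator is still polynomial in $q$.

Contraction inequalities of this shape go back to Eskin, Margulis and Mozes \cite{emm} and Eskin and Margulis \cite{em}, and functions that satisfy them are called Margulis functions. We use ours as a pessimistic estimator, in the spirit of Erd\H os and Selfridge \cite{es} and Raghavan \cite{raghavan}. Greedy digit by digit choices also appear in Korobov's construction of optimal coefficients \cite{korobov}, whose running time is at least linear in the modulus. All the estimates we need are proved below by elementary means.

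\subsection{Organisation of the paper}

Section~\ref{sec:words} contains the proof of Proposition~\ref{prop:reduction}, and Section~\ref{sec:fractions} contains the proof of Theorem~\ref{thm:fractions}. The two sections are independent. In Section~\ref{sec:further}, we treat other generating sets and isolate what is missing for words of length $O(\log q)$.

\subsection{Notation}

All implied constants are absolute, except in Section~\ref{sec:further}. We have made no effort to optimize them, or the exponent $6$. We count bit operations using schoolbook arithmetic, so the Euclidean algorithm on $n$-bit integers costs $O(n^2)$.

We use the same symbol for a word and for its value in $\SL_2(\Z)$, and $g^\T$ is the transpose of $g$. We write
\[
E(y)=\mat1y01,\qquad J=\mat01{-1}0,\qquad W=\mat0110 .
\]

\section{Building Positive Words}\label{sec:words}

In this section, we prove Proposition~\ref{prop:reduction}. Congruences between matrices are modulo $q$.

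We will use two symmetries. If $w$ is a positive word, then $WwW$ is the word obtained by exchanging $R$ and $L$, and $w^\T$ is obtained by exchanging them and reversing the order. Both are positive words of the same length as $w$.

\begin{lemma}\label{lem:euclid}
Let $a/c\in(0,1)$ be a reduced fraction. There is a positive word $w$ of length $S(a/c)-1$ such that both $wL$ and $wRW$ have first column $(a,c)^\T$. It can be found in $O(S(a/c)^2)$ bit operations, and $c<2^{S(a/c)}$.
\end{lemma}

\begin{proof}
Starting from $(a,c)$, repeatedly subtract the smaller entry from the larger one. We reach $(1,1)$ after $S(a/c)-1$ steps, and each step is a multiplication by $R^{-1}$ or $L^{-1}$. Hence $(a,c)^\T=w(1,1)^\T$ for a positive word $w$ of that length. The vector $(1,1)^\T$ is the first column of both $L$ and $RW$. Each letter at most doubles the larger entry, which gives the bounds on $c$ and on the running time.
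\end{proof}

The matrix $wRW$ has determinant $-1$. We use this to produce a positive relation. Deleting a letter from a relation then gives an inverse of a generator, as in \cite{ms}.

\begin{lemma}\label{lem:inverses}
Given a fraction $x$ over $1$ with $S(x)\le\ell$, we can find positive words of length at most $2\ell-1$ congruent to $R^{-1}$ and $L^{-1}$, and positive words of length at most $2\ell+1$ congruent to $J$ and $J^{-1}$.
\end{lemma}

\begin{proof}
Let $w$ be the word that Lemma~\ref{lem:euclid} attaches to $x$. From the first column and the determinant of $wRW$, we see that
\[
wRW\equiv\mat1b0{-1}
\]
for some $b$. The matrix on the right is an involution. Therefore
\[
(wR)\cdot W(wR)W\equiv I .
\]
The left hand side is a positive word of length $2S(x)$. If we delete its first letter, we get a word congruent to the inverse of that letter. Conjugation by $W$ gives the inverse of the other letter. Finally, $J=RL^{-1}R$ and $J^{-1}=LR^{-1}L$.
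\end{proof}

Substituting these words for every inverse letter in a long word would square the length. The following identity lets us invert a whole positive word with only two substitutions:
\begin{equation}\label{eq:inverse}
g^{-1}=Jg^\T J^{-1}\qquad\text{for all }g\in\SL_2(\Z).
\end{equation}

We also need two pieces of arithmetic in $\Z/q\Z$.

\begin{lemma}\label{lem:arithmetic}
Each of the following can be done deterministically in $O((\log q)^3)$ bit operations.
\begin{enumerate}
\item Given an integer $0\le z<q$, find $u_1,\ldots,u_4\in(\Z/q\Z)^\times$ with
\[
u_1^2-u_2^2-u_3^2+u_4^2\equiv24z\bmod q.
\]
\item Given $X\in\SL_2(\Z/q\Z)$, find $y_1,\ldots,y_4\in\Z/q\Z$ with
\[
X=E(y_1)^\T E(y_2)E(y_3)^\T E(y_4).
\]
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:arithmetic}, after deducing the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
We first call the subroutine with $u=1$ and apply Lemma~\ref{lem:inverses}.

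Now let $u$ be any unit. One more call and Lemma~\ref{lem:euclid} give a positive word $g=wL$ of length at most $\ell$ with
\[
g\equiv\mat u*0{u^{-1}} .
\]
By \eqref{eq:inverse},
\[
E(\pm u^2)\equiv gR^{\pm1}g^{-1}=g\,R^{\pm1}\,J\,g^\T J^{-1}.
\]
We replace $J$, $J^{-1}$ and, if it occurs, $R^{-1}$ by the words from Lemma~\ref{lem:inverses}. This represents $E(\pm u^2)$ by a positive word of length at most
\[
2\ell+(2\ell-1)+2(2\ell+1)=8\ell+1 .
\]

Next, let $0\le y<q$, and write $y=24z+\rho$ with $0\le\rho\le23$. With the units from item (1) of Lemma~\ref{lem:arithmetic}, we have
\[
E(y)\equiv R^{\rho}E(u_1^2)E(-u_2^2)E(-u_3^2)E(u_4^2).
\]
So four calls yield a positive word of length at most $32\ell+27$ for $E(y)$. Its transpose represents $E(y)^\T$.

By item (2) of Lemma~\ref{lem:arithmetic}, $X$ is a product of four such matrices. The total length is at most $128\ell+108$, and there are $1+4\cdot4=17$ calls. The denominator of a fraction over a unit is at least $q$, so $\log_2q<\ell$ by Lemma~\ref{lem:euclid}. Hence the remaining work costs $O(\ell^3)$.
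\end{proof}

\subsection{Finding units without factoring}\label{sec:arithmetic}

Lemma~\ref{lem:arithmetic} is easy when the prime factors of $q$ are known. A standard use of greatest common divisors makes them unnecessary.

\begin{lemma}\label{lem:splitting}
Let $F$ be a polynomial with integer coefficients. Suppose that no prime factor of $q$ divides all of $F(0),\ldots,F(4)$. Given these five values modulo $q$, we can find an integer $y$ with $\gcd(F(y),q)=1$ in $O((\log q)^3)$ bit operations.
\end{lemma}

\begin{proof}
Let $n=\lceil\log_2q\rceil$ and $Q_0=q$. For $i=0,\ldots,4$, compute
\[
Q_{i+1}=\gcd(Q_i,F(i)^n),\qquad q_i=Q_i/Q_{i+1},
\]
where the power is evaluated modulo $q$. Then $q_i$ is the largest divisor of $Q_i$ coprime to $F(i)$, and it is coprime to $Q_{i+1}$. Our assumption gives $Q_5=1$. Thus $q=q_0\cdots q_4$ with pairwise coprime factors, and we take $y$ with $y\equiv i\bmod q_i$ for each $i$.
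\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:arithmetic}]
For item (1), consider
\[
F(y)=(y+6)\,y\,(y-2z+6)(y-2z).
\]
The value $F(1)$ is odd. The polynomial has at most two roots modulo $3$, and at most four roots modulo any prime $p\ge5$. So Lemma~\ref{lem:splitting} applies, and we find $y$ for which all four factors are units modulo $q$. Call them $u_1,\ldots,u_4$, in the order shown. Then
\[
(u_1^2-u_2^2)-(u_3^2-u_4^2)=(12y+36)-(12(y-2z)+36)=24z .
\]

For item (2), let $(\alpha,\gamma)^\T$ be the first column of $X$. No prime factor of $q$ divides both $\gamma$ and $\gamma+\alpha$. By Lemma~\ref{lem:splitting}, we find $y$ such that $\gamma'=\gamma+\alpha y$ is a unit. Put $y'=(1-\alpha)/\gamma'$. The matrix $E(y')E(y)^\T X$ has determinant $1$ and first column $(1,\gamma')^\T$. It therefore equals $E(\gamma')^\T E(y_4)$, where $y_4$ is its upper right entry. We take $y_1=-y$, $y_2=-y'$ and $y_3=\gamma'$.
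\end{proof}

\section{Finding Small Partial Quotients}\label{sec:fractions}

We now turn to Theorem~\ref{thm:fractions}. Let $K\ge1$ be an integer, and define
\[
f(t)=\min\{t,\sqrt{Kt}\}\qquad(t>0).
\]
This function is increasing, and it satisfies
\begin{equation}\label{eq:f}
f(3t)\le3f(t)\quad(t>0),\qquad f(t)\ge\sqrt t\quad(t\ge1).
\end{equation}
For $x=[0;b_1,\ldots,b_r]$ with $b_r\ge2$, we set
\[
S_K(x)=\sum_{i=1}^r\lfloor f(b_i)\rfloor .
\]
The integer parts are there only so that $S_K$ can be computed exactly. Clearly $S_K(x)\le S(x)$. Moreover, a partial quotient $b_i\ge K$ contributes at least $K$, so
\begin{equation}\label{eq:threshold}
S_K(x)<K\quad\text{implies}\quad S(x)=S_K(x).
\end{equation}

The contraction inequality announced in Section~\ref{sec:outline} is the following.

\begin{prop}\label{prop:drift}
Let $K,m\ge1$ be integers and let $M=2^m$. For every rational $x\in(0,1)$ with denominator $c$, we have
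\[
\frac1M\sum_{j=0}^{M-1}S_K\Big(\frac{x+j}M\Big)\le6(m+1)\sqrt{\frac KM}\,S_K(x)+40m\log_2(Mc).
\]
\end{prop}

The proof occupies Sections~\ref{sec:approximations} and~\ref{sec:averaging}. We first show how the theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:fractions}]
Put
\[
n=\lceil\log_2q\rceil,\quad h=\lceil\log_2n\rceil,\quad K=2^{2h},\quad M=2^{3h},\quad T=\lceil4n/h\rceil .
\]
Let $c_0=2q$, and let $a_0$ be an odd integer with $0<a_0<2q$ and $a_0\equiv u\bmod q$. (If $q$ is even, then every representative of $u$ is odd.) The fraction $x_0=a_0/c_0$ lies over $u$. Since the sum of the partial quotients of a fraction in $(0,1)$ is at most its denominator, $S(x_0)\le2q$.

For bounded $q$, we simply output $x_0$. We may therefore assume that $q$ is so large that
\begin{equation}\label{eq:large}
6(3h+1)2^{-h/2}\le2^{-h/4}\le\tfrac12\qquad\text{and}\qquad5000hn<n^2 .
\end{equation}

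Suppose that $x_i=a_i/c_i$ has been constructed for some $i<T$. We compute $S_K((x_i+j)/M)$ for $j=0,\ldots,M-1$, choose the first $j$ for which it is minimal, and put
\[
a_{i+1}=a_i+jc_i,\qquad c_{i+1}=Mc_i,\qquad x_{i+1}=\frac{a_{i+1}}{c_{i+1}}=\frac{x_i+j}M .
\]
The output of the algorithm is $x_T$.

By induction, $c_i=2qM^i$, $0<a_i<c_i$ and $a_i\equiv a_0\bmod2q$. In particular, $a_i$ is coprime to $c_i$, and $x_i$ lies over $u$. We also have
\begin{equation}\label{eq:size}
\log_2c_T\le1+n+3hT\le1+13n+3h\le17n .
\end{equation}

A minimum is at most the corresponding average. So Proposition~\ref{prop:drift} with $m=3h$, together with \eqref{eq:large} and \eqref{eq:size}, gives
\[
S_K(x_{i+1})\le2^{-h/4}S_K(x_i)+2040hn\qquad(0\le i<T).
\]
We iterate this, using $2^{-hT/4}\le2^{-n}\le1/q$ and $S_K(x_0)\le2q$, and obtain
\[
S_K(x_T)\le2+4080hn\le5000hn<n^2\le K .
\]
By \eqref{eq:threshold}, it follows that $S(x_T)\le5000hn=O(\log q\log\log q)$.

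It remains to bound the running time. We evaluate $S_K$ at $TM=O(n^4)$ fractions, whose numerators and denominators have $O(n)$ bits by \eqref{eq:size}. For each of them, the Euclidean algorithm costs $O(n^2)$. A square root is needed only for partial quotients $b>K$, and it costs $O((\log b)^2)$. The logarithms of the partial quotients add up to $O(n)$, so the square roots also cost $O(n^2)$ per fraction. The total is $O(n^6)$.
\end{proof}

\subsection{Rational approximations}\label{sec:approximations}

Partial quotients transform in a complicated way under $x\mapsto(x+j)/M$. Rational approximations transform simply, so we express $S_K$ in terms of them.

Let $x\in(0,1)$ be rational with denominator $c$. For $y\in\Q$ with $y\ne x$, written in lowest terms with denominator $s\ge1$, we define
\[
H_x(y)=\frac1{s^2|x-y|}.
\]
Geometrically, $H_x(y)/2$ is the height that the vertical geodesic ending at $x$ reaches in the cusp of the modular surface, as seen from $y$.

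\begin{lemma}\label{lem:counting}
For $0<\eta\le1$, the number of rationals $y\ne x$ with $H_x(y)\ge\eta$ is at most $9\eta^{-1}\log_2(2c/\eta)$.
\end{lemma}

\begin{proof}
Let $y$ be such a rational, with denominator $s$. Since $|x-y|\ge1/(cs)$, we have $s\le c/\eta$. Hence $D\le s<2D$ for one of at most $\log_2(2c/\eta)$ powers of two $D\ge1$.

For a fixed $D$, the rationals in question lie in an interval of length $2/(\eta D^2)$, and any two of them are more than $1/(4D^2)$ apart. There are at most $8/\eta+1\le9/\eta$ of them.
\end{proof}

In particular, the following sum is finite:
\[
\Phi(x)=\sum_{\substack{y\in\Q\setminus\{x\}\\H_x(y)>2}}f(H_x(y)).
\]

\begin{lemma}\label{lem:comparison}
We have $\Phi(x)\le6S_K(x)$ and $S_K(x)\le\Phi(x)+4\log_2c$.
\end{lemma}

\begin{proof}
Write $x=[0;b_1,\ldots,b_r]$ with $b_r\ge2$. Let $y_i=[0;b_1,\ldots,b_i]$ be the convergents, and let $s_i$ be their denominators, with $y_0=0$, $s_0=1$ and $s_{-1}=0$. The usual formula for the error of a convergent reads
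\[
H_x(y_i)=[b_{i+1};b_{i+2},\ldots,b_r]+\frac{s_{i-1}}{s_i}\qquad(0\le i<r).
\]
It shows that
\begin{equation}\label{eq:convergents}
b_{i+1}\le H_x(y_i)\le b_{i+1}+2\le3b_{i+1}.
\end{equation}

Legendre's theorem \cite[Theorem 19]{khinchin} states that a reduced fraction $y$ with denominator $s$ and $|x-y|<1/(2s^2)$ is a convergent of $x$. Thus each $y$ that occurs in $\Phi(x)$ is one of $y_0,\ldots,y_{r-1}$. By \eqref{eq:f} and \eqref{eq:convergents},
\[
\Phi(x)\le3\sum_{i=1}^rf(b_i)\le6S_K(x),
\]
where we used that $f(b_i)\ge1$ in the last step.

Conversely, if $b_{i+1}\ge3$, then $y_i$ occurs in $\Phi(x)$ and contributes at least $f(b_{i+1})$. Every other partial quotient contributes at most $2$ to $S_K(x)$. So $S_K(x)\le\Phi(x)+2r$. Finally, $r\le2\log_2c$, because $s_i\ge2s_{i-2}$ for $i\ge2$ and $s_r\ge2s_{r-1}$.
\end{proof}

\subsection{Averaging over the new digit}\label{sec:averaging}

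\begin{proof}[Proof of Proposition~\ref{prop:drift}]
For $y\in\Q$ and $0\le j<M$, write $y^{(j)}=(y+j)/M$. The map $y\mapsto y^{(j)}$ is a bijection of $\Q$, and $x^{(j)}\in(0,1)$.

Let $y=p/s\ne x$ be in lowest terms, so that $y^{(j)}=(p+js)/(Ms)$. As $p+js$ is coprime to $s$, the denominator of $y^{(j)}$ in lowest terms is $Ms/e$, where
\[
e=\gcd(p+js,M).
\]
Since $|x^{(j)}-y^{(j)}|=|x-y|/M$, we get
\begin{equation}\label{eq:hecke}
H_{x^{(j)}}(y^{(j)})=\frac{e^2}M\,H_x(y).
\end{equation}

For fixed $y$, a given divisor $e$ of $M$ arises from at most $M/e$ values of $j$. This is trivial for $e=1$. If $e>1$ and $s$ is even, then $p+js$ is odd, and $e$ does not arise at all. If $s$ is odd, then the condition $e\mid p+js$ determines $j$ modulo $e$. Hence \eqref{eq:hecke} gives
\begin{equation}\label{eq:average}
\frac1M\sum_{j=0}^{M-1}\Phi(x^{(j)})\le\sum_{e\mid M}\frac1e\sum_{\substack{y\ne x\\e^2H_x(y)>2M}}f\Big(\frac{e^2}MH_x(y)\Big).
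\end{equation}
We split the right hand side into two parts.

First consider the terms with $H_x(y)>2$. By the definition of $f$ and \eqref{eq:f},
\[
\frac1ef\Big(\frac{e^2}MH_x(y)\Big)\le\sqrt{\frac KM}\sqrt{H_x(y)}\le\sqrt{\frac KM}\,f(H_x(y)).
\]
The number $M$ has $m+1$ divisors, so these terms contribute at most
\[
(m+1)\sqrt{K/M}\,\Phi(x).
\]

Now consider the terms with $H_x(y)\le2$. Fix $e$, and put $\lambda=e^2/M$. There are no such terms unless $\lambda>1$, in which case $\lambda$ is a power of two with $2\le\lambda\le M$. The values $H_x(y)$ then lie in $(2/\lambda,2]$. We divide this interval into the ranges $(\eta,2\eta]$ with
\[
\eta=1,\ \tfrac12,\ \ldots,\ 2/\lambda .
\]
There are $\log_2\lambda\le m$ ranges. By Lemma~\ref{lem:counting} and $\eta\ge2/M$, each range accounts for at most $9\eta^{-1}\log_2(Mc)$ rationals $y$. For each of these, $f(\lambda H_x(y))\le2\lambda\eta$. The terms with $H_x(y)\le2$ therefore contribute at most
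\[
\sum_{e\mid M}\frac1e\cdot\frac{e^2}M\cdot18m\log_2(Mc)\le36m\log_2(Mc)
\]
to \eqref{eq:average}, since the sum of the divisors of $M$ is less than $2M$.

We have shown that
\[
\frac1M\sum_{j=0}^{M-1}\Phi(x^{(j)})\le(m+1)\sqrt{\frac KM}\,\Phi(x)+36m\log_2(Mc).
\]
The denominator of $x^{(j)}$ is at most $Mc$. By Lemma~\ref{lem:comparison}, we have $S_K(x^{(j)})\le\Phi(x^{(j)})+4\log_2(Mc)$ and $\Phi(x)\le6S_K(x)$. The proposition follows.
\end{proof}

\begin{remark}
Both regimes of $f$ are needed in this argument. With the weight $f(t)=t$, the factor in front of $\Phi(x)$ would be $\sum_{e\mid M}e/M$, which exceeds $1$, and we would have no contraction. The weight $f(t)=\sqrt t$ contracts, but a bound on the sum of the square roots of the partial quotients does not determine $S(x)$ accurately enough.
\end{remark}

\section{Other generators and shorter words}\label{sec:further}

If we allow inverses, then the choice of $R$ and $L$ is not important.

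\begin{prop}\label{prop:subgroups}
Let $\Gamma\le\SL_2(\Z)$ be a subgroup that contains the kernel of reduction modulo $N$, and let $\Sigma$ be a finite generating set of $\Gamma$. There is a deterministic polynomial time algorithm that, given $q\ge3$ coprime to $N$ and $X\in\SL_2(\Z/q\Z)$, represents $X$ by a word in $\Sigma\cup\Sigma^{-1}$ of length $O_{N,\Sigma}(\log q\log\log q)$.
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:main} with modulus $Nq$ to the element that is $X$ modulo $q$ and $I$ modulo $N$. The resulting positive word $w$ has its value in $\Gamma$.

We now use Schreier rewriting. Fix representatives for $\Gamma\backslash\SL_2(\Z)$, one of which is $I$. For each representative $\sigma$ and each letter $A\in\{R,L\}$, write $\sigma A=\gamma_{\sigma,A}\sigma'$ with $\sigma'$ a representative and $\gamma_{\sigma,A}\in\Gamma$. Fix a word in $\Sigma\cup\Sigma^{-1}$ for each of the finitely many elements $\gamma_{\sigma,A}$. Reading $w$ from left to right, starting with $\sigma=I$, expresses it as a product of such elements, one for each letter, followed by a representative. This last representative is $I$, because $w\in\Gamma$.
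\end{proof}

For example, this applies with $N=4$ to the free group generated by $R^2$ and $L^2$. We do not obtain positive words in $R^2$ and $L^2$, so the proposition says nothing about the security of the corresponding hash function of Bromberg, Shpilrain and Vdovina \cite{bsv}.

Proposition~\ref{prop:reduction} loses only a constant factor. Hence a solution to the following problem would give words of the optimal length $O(\log q)$, for all moduli and without inverses.

\begin{problem}
Given $q$ and $u\in(\Z/q\Z)^\times$, find a fraction $x$ over $u$ with $S(x)=O(\log q)$ in time polynomial in $\log q$.
\end{problem}

By the results of \cite{ruk,abh} mentioned in the introduction, such fractions form a vanishing proportion of those with a given denominator of size $q^{O(1)}$. Our algorithm is only shown to do as well as an average choice of digits, so a different idea seems to be required.

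\end{document}
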